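# Quasi-isometry and commensurability of hyperbolic groups are undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a hyperbolic group $\Gamma_*$ such that no algorithm decides whether a given hyperbolic group is quasi-isometric to $\Gamma_*$, whether it is commensurable with $\Gamma_*$, or whether its boundary is homeomorphic to $\partial\Gamma_*$. The quasi-isometry class of $\Gamma_*$ is not even recursively enumerable. All the groups involved are one-ended, torsion-free and virtually special, and have one-dimensional boundary.

## 1. Introduction

Given finite presentations of two hyperbolic groups, can one decide whether the groups are quasi-isometric? The same question arises for abstract commensurability and for homeomorphism of Gromov boundaries. These three relations fit into the chain

$$\text{isomorphic}\Rightarrow\text{commensurable}\Rightarrow\text{quasi-isometric}\Rightarrow\text{homeomorphic boundaries}.$$

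### Previous results

The isomorphism problem for hyperbolic groups is solvable, by work of Sela [Se], Dahmani–Groves [DGr1] and Dahmani–Guirardel [DGu]. Several quasi-isometry invariants are accessible too: one can compute the number of ends (Gerasimov; see [DGr2]) and the JSJ decomposition (Barrett [Ba]). Cashen and Martin [CMar] reduce the classification of boundaries to a relative problem for JSJ vertex groups. Under a rigidity hypothesis they do the same for quasi-isometry.

On the negative side, many problems about subgroups and quotients of hyperbolic groups are unsolvable [Ri, BMS, BW]. Arzhantseva, Lafont and Minasyan [ALM] constructed a class of groups with solvable isomorphism problem and unsolvable commensurability problem. Their groups are neither hyperbolic nor residually finite.

I know of no previous solution of any of the three problems above for hyperbolic groups.

### New results

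**Theorem A.** *Let $K_{\rm yes},K_{\rm no}\subset\mathbb N$ be disjoint recursively enumerable sets. There are a finite aspherical 2-complex $X_*$ and a computable sequence of finite aspherical 2-complexes $X_k$, with fundamental groups $\Gamma_*$ and $\Gamma_k$, such that the following hold.*

1. *All these groups are one-ended, torsion-free, hyperbolic and virtually special, with one-dimensional boundary.*
2. *If $k\in K_{\rm yes}$, then $X_k$ and $X_*$ have a common finite cover.*
3. *If $k\notin K_{\rm no}$, then $X_k$ and $X_*$ have isomorphic universal covers.*
4. *If $k\in K_{\rm no}$, then $\partial\Gamma_k$ is not homeomorphic to $\partial\Gamma_*$.*

Let $\mathcal C$ be the class of groups having the properties listed in (1).

**Corollary B.** *There is a group $\Gamma_*\in\mathcal C$ with the following properties.*

* **(a)** *Let $\sim$ be any relation on hyperbolic groups that is implied by commensurability and implies homeomorphism of boundaries. No algorithm decides, from a presentation of $\Gamma\in\mathcal C$, whether $\Gamma\sim\Gamma_*$. In particular, the quasi-isometry, commensurability and boundary homeomorphism problems are unsolvable.*
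* **(b)** *The set of finite presentations of groups quasi-isometric to $\Gamma_*$ is not recursively enumerable.*
* **(c)** *Commensurability with $\Gamma_*$ remains undecidable when $\Gamma\in\mathcal C$ is promised to be quasi-isometric to $\Gamma_*$.*
* **(d)** *For $\Gamma\in\mathcal C$ commensurable with $\Gamma_*$, the indices needed to reach isomorphic subgroups have no bound computable from a presentation of $\Gamma$.*

Dimension one is optimal. Hyperbolic groups with boundary of smaller dimension are virtually free, and for them all three relations are determined by the number of ends. Groups in $\mathcal C$ are residually finite, and we make no use of the recently announced hyperbolic group that is not residually finite [OAI].

### Method

The main idea comes from Kapovich and Kleiner's construction of topologically rigid groups [KK]. They form a twisted double and show that the topology of its boundary remembers the vertex spaces and the pattern along which they are glued. We make such a pattern carry a computation.

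We join two copies of a Rips complex along a two-sheeted cover of a graph, twisted by an $\mathbb F_2$-valued cochain. If the cochain becomes a coboundary in some cover, the twist can be undone in that cover. Otherwise it is visible in the topology of the boundary.

The twist resembles the graph construction of Cai, Fürer and Immerman [CFI]. We detect it with Whitehead graphs, following Otal [Ot] and Cashen–Macura [CMac]. Section 2 uses Post's encoding of Turing machines and the Magnus expansion. It is in the spirit of the inseparability theorems of Gurevich [Gu] and Slobodskoi [Sl], and of Rauzy's groups with uncomputable finite quotients [Ra].

### Results used

Besides standard facts about hyperbolic groups and Bass–Serre theory, we use the following.

* **(R1)** If $R$ is a finitely presented associative unital ring and $n\ge4$, then the Steinberg group $\mathrm{St}_n(R)$ is finitely presented [KM].
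* **(R2)** For every finitely presented group $Q$ there is an exact sequence $1\to N\to G\to Q\to1$ with $N\neq1$ finitely generated and $G$ given by a finite aspherical $C'(1/6)$ presentation [Ri]. The group $G$ is torsion-free and hyperbolic. It is virtually special [W1, A].
* **(R3)** An amalgam of torsion-free hyperbolic groups over an infinite cyclic subgroup is hyperbolic if that subgroup is maximal cyclic in one factor [BF, KhM].
* **(R4)** A hyperbolic amalgam of virtually special hyperbolic groups over a quasiconvex subgroup is virtually special ([W2]; see [A, §10]).
* **(R5)** A torsion-free hyperbolic group $G$ satisfies $\dim\partial G=\operatorname{cd}G-1$ [BM]. If this dimension is one and $G$ does not split over a trivial or cyclic subgroup, then $\partial G$ is a Menger curve or a Sierpiński carpet [KK].

## 2. Encoding a machine in linear equations

### A monoid

Fix a deterministic Turing machine with one two-way infinite tape. The tape has two tracks. The first has entries in $\{0,1\}$ and is never altered. Write $\square=(0,\text{blank})$ and $x=(1,\text{blank})$.

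On input $k$, the tape contains $x^k$ surrounded by $\square$'s, and the head is immediately to the right of the input, in state $q_0$. There are two halting states, $q_{\rm yes}$ and $q_{\rm no}$. We choose the machine so that it reaches $q_{\rm yes}$ exactly when $k\in K_{\rm yes}$, and $q_{\rm no}$ exactly when $k\in K_{\rm no}$.

Let $\Sigma$ consist of the tape letters, the states, and three further letters $y,\#,z$. A *configuration* is a word $yUqU'\#$, where $q$ is a state and $U,U'$ are words in the tape letters. Introduce the following rules:

* $qs\to s'q'$, for an instruction $(q,s)\mapsto(q',s',\text{right})$;
* $rqs\to q'rs'$ for each tape letter $r$, and $yqs\to yq'\square s'$, for an instruction $(q,s)\mapsto(q',s',\text{left})$;
* $q\#\to q\square\#$, for each non-halting state $q$.

The rules and their reverses take configurations to configurations. Exactly one rule applies to a non-halting configuration, and none applies to a halting one. Put $w=q_0\#$, so that the initial configuration is $yx^kw$.

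Let $\Pi$ be the monoid generated by $\Sigma$ with relations

$$z\sigma=\sigma z\quad(\sigma\in\Sigma),\qquad L=zL'\quad\text{for each rule }L\to L'.$$

Thus $z$ counts steps. Give degree one to $y$ and to the tape letters with first track $1$, and degree zero to all other letters. The relations preserve degree. Let $W_k$ be the set of words equal to $yx^kw$ in $\Pi$.

**Lemma 2.1.**

1. *Every word in $W_k$ has degree $k+1$. If $m$ is a word in $x,y$ and $mw\in W_k$, then $m=yx^k$.*
2. *Some word in $W_k$ contains $q_{\rm no}$ if and only if $k\in K_{\rm no}$.*
3. *If $k\in K_{\rm yes}$, then $W_k$ is finite.*

*Proof.* Consider the directed graph whose vertices are pairs $(j,C)$, with $j\ge0$ and $C$ a configuration. It has an edge $(j,C)\to(j+1,C')$ whenever a rule takes $C$ to $C'$.

To a word in $W_k$ associate its number of $z$'s and the word left after deleting them. Applying a relation either preserves this pair or moves it along an edge, in one direction or the other. So the pair lies in the connected component of $(0,yx^kw)$. In particular, if $mw\in W_k$ then $mw$ is a configuration, so $m=yx^j$. Comparing degrees proves (1).

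Every vertex has at most one outgoing edge, so the forward paths from any two vertices of a component merge. Hence the component contains a halting vertex only if the computation on input $k$ reaches that vertex. Conversely, following the computation produces words in $W_k$. This proves (2).

If the computation ends at $(n,C)$, then every vertex of the component reaches $(n,C)$ in at most $n$ steps. Each vertex has finitely many incoming edges and corresponds to finitely many words. This proves (3). ∎

### A group

Let $R$ be the unital $\mathbb F_2$-algebra generated by $\Sigma$ and by two-sided inverses of $1+x$ and $1+y$, subject to the relations of $\Pi$ and to $q_{\rm no}=0$. It is a finitely presented ring.

Recall that $\mathrm{St}_4(R)$ has generators $e_{ij}(r)$, for $1\le i\ne j\le4$ and $r\in R$, and relations

$$e_{ij}(r)e_{ij}(r')=e_{ij}(r+r'),\qquad [e_{ij}(r),e_{jl}(r')]=e_{il}(rr')\quad(i\ne l),$$

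$$[e_{ij}(r),e_{lm}(r')]=1\quad(j\ne l,\ i\ne m).$$

Let $F$ be free on $u,v$, and define $\mu:F\to R^\times$ by $\mu(u)=1+x$ and $\mu(v)=1+y$. Let $f\in F$ act on $\mathrm{St}_4(R)$ by

$$e_{ij}(r)\mapsto e_{ij}(d_ird_j^{-1}),\qquad(d_1,d_2,d_3,d_4)=(\mu(f),1,1,1).$$

This preserves the relations. Put

$$Q=\mathrm{St}_4(R)\rtimes F,\qquad a=e_{12}(w).$$

The group $Q$ is finitely presented by (R1), and $faf^{-1}=e_{12}(\mu(f)w)$ for $f\in F$.

Let $M_k$ be the finite algebra obtained from the free algebra $\mathbb F_2\langle x,y\rangle$ by killing all words of length greater than $k+1$. Define $\rho_k:Q\to M_k^\times$ by killing $\mathrm{St}_4(R)$ and sending $u\mapsto1+x$ and $v\mapsto1+y$. Let $E_k$ be its image. Let $\varphi_k:M_k\to\mathbb F_2$ be the coefficient of $yx^k$. These finite data are computable from $k$.

**Proposition 2.2.**

1. *If $k\in K_{\rm no}$, there are $f_1,\dots,f_n\in F$ with*
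$$\prod_j f_jaf_j^{-1}=1\ \text{ in }Q,\qquad\sum_j\varphi_k(\rho_k(f_j))=1.$$
2. *If $k\notin K_{\rm no}$, there are a quotient $\bar Q$ of $Q$ through which $\rho_k$ factors, and a function $h:\bar Q\to\mathbb F_2$, such that for all $g\in\bar Q$,*
$$h(gu)=h(gv)=h(g),\qquad h(ga)=h(g)+\varphi_k(\rho_k(g)).$$
*If $k\in K_{\rm yes}$, then $\bar Q$ can be taken finite.*

*Proof.* (1) In the group algebra $\mathbb F_2[F]$, write $(v-1)(u-1)^k=\sum_jf_j$. The displayed product is then $e_{12}(yx^kw)$. It is trivial because $yx^kw=0$ in $R$, by Lemma 2.1(2). The displayed sum is $\varphi_k(yx^k)=1$.

(2) Let $\lambda:\mathbb F_2\langle\Sigma\rangle\to\mathbb F_2$ be the linear extension of the indicator function of $W_k$. Let $J$ be the two-sided ideal generated by the relations of $\Pi$, the letter $q_{\rm no}$, and all words of degree greater than $k+1$. If $k\in K_{\rm yes}$, include also all words longer than the longest word in $W_k$. By Lemma 2.1, $\lambda$ vanishes on $J$.

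Put $\bar R=\mathbb F_2\langle\Sigma\rangle/J$. This ring is finite if $k\in K_{\rm yes}$. Since $x$ and $y$ are nilpotent in $\bar R$, there is a natural homomorphism $R\to\bar R$. There is also a natural homomorphism $M_k\to\bar R$, and Lemma 2.1(1) gives

$$\lambda(pw)=\varphi_k(p)\qquad(p\in M_k).\tag{2.1}$$

Define $\tau:Q\to\mathrm{GL}_4(\bar R)$ by sending Steinberg generators to elementary matrices and $f\in F$ to $\operatorname{diag}(\mu(f),1,1,1)$. Let $\bar Q$ be the image of $(\tau,\rho_k)$, and let $H\le\bar Q$ be generated by the images of $u,v,a$. For $\eta\in H$, the matrix $\tau(\eta)$ has the form

$$\begin{pmatrix}\rho_k(\eta)&\beta(\eta)\\0&1\end{pmatrix}\oplus I_2,$$

where $\rho_k(\eta)$ is read in $\bar R$. Matrix multiplication gives

$$\beta(\eta u)=\beta(\eta v)=\beta(\eta),\qquad\beta(\eta a)=\beta(\eta)+\rho_k(\eta)w.$$

Since $\rho_k(H)=E_k$, we can choose a representative $g_0\in\ker\rho_k$ of each left coset of $H$ in $\bar Q$. Set $h(g_0\eta)=\lambda(\beta(\eta))$. The required equations follow from (2.1). ∎

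## 3. The twisted doubles

Apply (R2) to $Q$, obtaining $1\to N\to G\to Q\to1$. Let $P$ be the aspherical presentation complex of $G$.

Call a compact metrizable space *solid* if it has more than one point, is connected, and remains connected after the removal of any finite set.

**Lemma 3.1.** *The boundary $\partial G$ is solid.*

*Proof.* Suppose that $G$ splits over a trivial or cyclic subgroup $C$, and consider its minimal action on the Bass–Serre tree.

If $N$ fixes a vertex, then its fixed subtree is $G$-invariant and hence is the whole tree. So $N$ is infinite cyclic. This is impossible for a normal subgroup of a non-elementary hyperbolic group.

Otherwise, being finitely generated, $N$ has a unique minimal subtree and acts cocompactly on it. That subtree is $G$-invariant, so it is the whole tree. Thus $N\backslash G/C$ is finite and $Q$ is virtually cyclic. This is impossible because $Q$ maps onto $F$.

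So $G$ has no such splitting. In particular it is one-ended, and $\operatorname{cd}G=2$. By (R5), $\partial G$ is a Menger curve or a Sierpiński carpet. Both are solid. ∎

Choose nontrivial lifts of $u,v,a$ to $G$, denoted by the same letters, and nontrivial generators $n_1,\dots,n_r$ of $N$. The elements of

$$S=\{u,v,a,n_1,\dots,n_r\}$$

are the *red labels*. Represent each by an edge loop in $P$. Add one *blue label* $b$, which represents $1\in G$ and is given by the constant loop.

For $s\in S$, let $L_s$ be a closed orientable surface of genus two. Let $L_b=P$. In each $L_s$, including $L_b$, fix an edge loop $\gamma_s$ generating a maximal infinite cyclic subgroup of $\pi_1L_s$.

Let $\Omega$ be a quotient group of $G$, and let $c:\Omega\times S\to\mathbb F_2$ be any function. We always extend $c$ by $c(\omega,b)=1$. Let $P_\Omega\to P$ be the cover with vertex set $\Omega$. The loop $s$ lifts to a path $s_\omega$ from $\omega$ to $\omega s$.

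**Construction.** Take two copies $P_\Omega^\pm$ of $P_\Omega$. For each $(\omega,i)\in\Omega\times\mathbb F_2$, add an edge $t(\omega,i)$ from $\omega^+$ to $\omega^-$. Call the resulting connected complex $Y(\Omega)$. For every $(\omega,i)$ and every $s\in S\cup\{b\}$, it contains the loop

$$\ell_c(\omega,i,s)=t(\omega,i)\cdot s_\omega^-\cdot t\big(\omega s,\,i+c(\omega,s)\big)^{-1}\cdot(s_\omega^+)^{-1}.$$

For each triple $(\omega,i,s)$, take a new copy of $L_s$ and join its loop $\gamma_s$ to $\ell_c(\omega,i,s)$ by an annulus. These copies are the *red* and *blue pieces*, according to the label $s$. Call the resulting 2-complex $X(\Omega,c)$.

Define

$$X_*=X(\{1\},0),\qquad X_k=X(E_k,c_k),$$

where $c_k(\omega,a)=\varphi_k(\omega)$ and $c_k(\omega,s)=0$ for the other red labels. The finite complex $X_k$ is computable from $k$.

**Lemma 3.2.**

1. *If $\Omega'\to\Omega$ is a map of quotients of $G$ and $c'$ is the pullback of $c$, then $X(\Omega',c')$ covers $X(\Omega,c)$ with degree $|\ker(\Omega'\to\Omega)|$.*
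2. *If $h:\Omega\to\mathbb F_2$ satisfies $c(\omega,s)=h(\omega)+h(\omega s)$ for all $\omega\in\Omega$ and $s\in S$, then $X(\Omega,c)\cong X(\Omega,0)$.*

*Proof.* (1) The natural map $Y(\Omega')\to Y(\Omega)$ is a covering. The lifts of $\ell_c(\omega,i,s)$ are exactly the closed loops $\ell_{c'}(\omega',i,s)$ with $\omega'\mapsto\omega$. So the covering extends over the annuli and pieces.

(2) Take the identity on $P_\Omega^\pm$ and send $t(\omega,i)$ to $t(\omega,i+h(\omega))$. This takes $\ell_c(\omega,i,s)$ to $\ell_0(\omega,i+h(\omega),s)$ for every label, including $b$. It therefore extends over the annuli and pieces. ∎

**Proof of Theorem A(2) and (3).** Let $k\notin K_{\rm no}$, and take $\bar Q$ and $h$ from Proposition 2.2(2). The $n_j$ are trivial in $\bar Q$, so the pullback of $c_k$ to $\bar Q$ satisfies the hypothesis of Lemma 3.2(2). Hence $X(\bar Q,0)$ covers both $X_k$ and $X_*$. These covers are finite when $k\in K_{\rm yes}$. ∎

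From now on, $X=X(\Omega,c)$ denotes $X_*$ or some $X_k$. Put $Y=Y(\Omega)$, $V=\pi_1Y$ and $\Gamma=\pi_1X$.

The group $V$ is the free product of two finite-index subgroups of $G$ and a finitely generated free group. The lifts of each attaching loop do not backtrack in the Bass–Serre tree dual to the $t$-edges. For a red label this holds because $s\ne1$ in $G$. For the blue label it holds because the loop uses two different $t$-edges. So each attaching loop has infinite order in $V$.

Thus $X$ is a graph of aspherical spaces with injective edge maps. It is therefore aspherical, and $\Gamma$ is torsion-free with $\operatorname{cd}\Gamma\le2$. Attaching the pieces one at a time, (R3) and (R4) show that $\Gamma$ is hyperbolic and virtually special. We prove one-endedness in the next section.

## 4. Connected subsets of the boundary

### Trees of spaces

We recall the description of the boundary used in [KK]; see also [Bo, §1]. Consider a finite graph of finite complexes with hyperbolic fundamental group $\Delta$, whose edge spaces are points or $\pi_1$-injective circles. Give its universal cover an invariant geodesic metric. For a subset $U$ of this cover, let $\Lambda U\subset\partial\Delta$ be its limit set.

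If two sequences converge to the same boundary point, then so do the geodesics joining their terms. This gives:

**(S)** If every path from $U$ to $U'$ meets $M$, then $\Lambda U\cap\Lambda U'\subset\Lambda M$.

For a vertex or edge $\alpha$ of the Bass–Serre tree, let $\partial\alpha$ be the limit set of the corresponding vertex or edge space. An edge space has zero or two limit points. For an oriented edge $e$ with reverse $\bar e$, let $D(e)$ be the limit set of the closed half-space into which $e$ points.

The edge spaces are uniformly quasiconvex. Hence so are the vertex spaces and half-spaces, because a geodesic leaving one of them must return through the same edge space. In particular, for a vertex $p$, the set $\partial p$ is a copy of the boundary of the vertex group. Moreover:

* **(T1)** $D(e)$ and $D(\bar e)$ are closed, their union is $\partial\Delta$, and their intersection is $\partial e$.
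* **(T2)** For each vertex $p$, the boundary $\partial\Delta$ is the union of $\partial p$ and the sets $D(e)$ with $e$ leaving $p$.
* **(T3)** Along a geodesic ray $e_1,e_2,\dots$ in the tree, $\operatorname{diam}D(e_n)\to0$.

Here (T1) follows from (S). For (T2), a geodesic ray either eventually stays in one half-space at $p$, or returns to a fixed neighbourhood of the vertex space at arbitrarily large times. Property (T3) holds because the half-spaces are uniformly quasiconvex and leave every bounded set.

By (T1), for distinct edges $e,e'$ leaving $p$,

$$D(e)\cap\partial p=\partial e,\qquad D(e)\cap D(e')=\partial e\cap\partial e'.\tag{4.1}$$

**Lemma 4.1.** *Every solid subset $C\subset\partial\Delta$ lies in $\partial p$ for some vertex $p$.*

*Proof.* For each edge $e$, the set $C\setminus\partial e$ is nonempty and connected. By (T1), $C$ lies in exactly one of $D(e)$ and $D(\bar e)$. Orient each edge towards $C$. By (T3) there is no infinite directed path, so some vertex $p$ has all its edges pointing towards it. For every $e$ leaving $p$ we then have $C\cap D(e)\subset\partial e\subset\partial p$. Now apply (T2). ∎

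### The pattern in our complexes

Fix a lift $\widetilde Y\subset\widetilde X$ of $Y$. We use two trees.

The tree $\mathcal T$ comes from cutting $X$ along all the annuli. Its vertices are *central* (lifts of $Y$), *red* or *blue*. Let $o$ be the vertex corresponding to $\widetilde Y$, so that $\partial o=\partial V\subset\partial\Gamma$. Each edge $\varepsilon$ at $o$ corresponds to a strip attached to $\widetilde Y$ along a bi-infinite lift of an attaching loop. We call this lift a *red* or *blue line*. Its two endpoints form $\partial\varepsilon$. For a red line, the adjacent red vertex has a circle as its limit set. This *red circle* meets $\partial V$ exactly in the endpoints of the line.

The tree $T$ comes from cutting $Y$ at the midpoints of the $t$-edges. A vertex $p$ of $T$ corresponds to a copy $\widetilde P_p\subset\widetilde Y$ of the universal cover of $P$, so $\partial p\cong\partial G$. For an edge $e$ of $T$, the set $D(e)$ is a nonempty open and closed subset of $\partial V$. By (T2) and (4.1),

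$$\partial V=\partial p\ \sqcup\bigsqcup_{e\text{ leaving }p}D(e).\tag{4.2}$$

Every red or blue line projects to a bi-infinite geodesic in $T$. Its endpoints therefore lie in none of the sets $\partial p$, for $p$ a vertex of $T$.

The *Whitehead graph* $\mathrm{Wh}(p)$ has one vertex for each edge of $T$ leaving $p$. Each line through $p$ gives an edge, of the same colour, joining the two edges of $T$ that the line uses there.

Identify the vertex set of $\widetilde P_p$ with $G$, compatibly with the projection $g\mapsto\bar g\in\Omega$. By construction, $\mathrm{Wh}(p)$ has vertex set $G\times\mathbb F_2$. Its red edges join

$$(g,i)\quad\text{to}\quad(gs,\ i+c(\bar g,s)),\qquad s\in S,\tag{4.3}$$

and its blue edges join $(g,0)$ to $(g,1)$. Since $u$ has infinite order, every vertex lies on an embedded bi-infinite red path.

**Lemma 4.2.** *If $X=X_*$, red edges preserve the coordinate $i$. If $X=X_k$ with $k\in K_{\rm no}$, then $(g,0)$ and $(g,1)$ are joined by a red path, for every $g\in G$.*

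*Proof.* The first statement is immediate from (4.3).

For the second, take $f_1,\dots,f_n$ from Proposition 2.2(1), written as words in $u^{\pm1},v^{\pm1}$. The word $\prod_jf_jaf_j^{-1}$ represents an element of $N$. Append a word in the $n_j^{\pm1}$ to obtain a word $\theta$ that is trivial in $G$.

Read $\theta$ as a red path starting at $(g,0)$, where $\bar g=1$. Only the letters $a$ can change the second coordinate, and the total change is $\sum_j\varphi_k(\rho_k(f_j))=1$. So the path ends at $(g,1)$.

For general $g$, choose a word $\delta$ in $u^{\pm1},v^{\pm1}$ with $\overline{g\delta}=1$, and read $\delta\theta\delta^{-1}$. ∎

For $M\subset\partial V$, let $M^+$ be the union of $M$ and the red circles of all red lines with both endpoints in $M$.

**Lemma 4.3.** *The following sets are connected:*

1. *$D(e)^+$, for every oriented edge $e$ of $T$;*
2. *$\big(\bigcup_{e\in I}D(e)\big)^+$, where $I$ is the vertex set of a component of the red subgraph of some $\mathrm{Wh}(p)$;*
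3. *$(\partial V)^+$.*

*Proof.* (1) Let $f:D(e)^+\to\{0,1\}$ be continuous. It is constant on each red circle, so it suffices to show that it is constant on $D(e)$. Suppose it is not.

Starting from $e$, move forward in $T$ through edges $e'$ for which $f$ is nonconstant on $D(e')$. By (T3) and uniform continuity on $D(e)$, this process stops. We obtain an edge $e'$, ending at a vertex $p$, such that $f$ is nonconstant on $D(e')$ but constant on $D(d)$ for each edge $d\ne\bar e'$ leaving $p$.

The function $f$ is also constant on the connected set $\partial p$, say with value $0$. Let $J$ be the set of those edges $d\neq \bar e'$ leaving $p$ for which $f=1$ on $D(d)$. By (4.2), the nonempty compact set $D(e')\cap f^{-1}(1)$ is the disjoint union of the nonempty open sets $D(d)$, $d\in J$. Hence $J$ is finite and nonempty.

Suppose that $d\in J$ has a red neighbour $d'\ne\bar e'$ in $\mathrm{Wh}(p)$. Then a red circle in $D(e)^+$ meets both $D(d)$ and $D(d')$, so $d'\in J$. A red path can therefore leave $J$ only through the vertex $\bar e'$. But an embedded bi-infinite red path through a vertex of $J$ must leave $J$ in both directions. This is a contradiction.

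(2) This follows from (1), because each red edge of $\mathrm{Wh}(p)$ supplies a circle joining the two corresponding sets $D(e)$.

(3) Choose distinct edges $e,e'$ leaving a vertex $p$. The sets $D(\bar e)$ and $D(\bar e')$ cover $\partial V$, and both contain $\partial p$. By (1), $\partial V$ lies in one component of $(\partial V)^+$. Every added circle meets $\partial V$. ∎

**Completion of the proof of Theorem A(1).** By Lemma 4.3(3), the limit set of each central vertex of $\mathcal T$ lies in one component of $\partial\Gamma$. The limit sets of red and blue vertices are connected, and limit sets of adjacent vertices intersect. So all vertex limit sets lie in one component. Their union is $\Gamma$-invariant and therefore dense. Hence $\partial\Gamma$ is connected and $\Gamma$ is one-ended. By (R5), $\dim\partial\Gamma=1$. ∎

## 5. The boundary detects the twist

Let $Z$ be a compact metrizable space. A *block* of $Z$ is a maximal solid subset. A block is *linked* if it meets another block, and *isolated* otherwise. A subset of $Z$ is *thin* if it meets every linked block in a finite set. Consider the following property, which is invariant under homeomorphism.

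> **(P)** Some linked block contains distinct points $\xi,\eta$ such that, for every isolated block $A$, there is a thin connected subset of $Z\setminus A$ containing $\xi$ and $\eta$.

We show that $\partial\Gamma_k$ has (P) when $k\in K_{\rm no}$, and that $\partial\Gamma_*$ does not. This will prove Theorem A(4).

**Lemma 5.1.** *The isolated blocks of $\partial\Gamma$ are the $\Gamma$-translates of the sets $\partial p$, for vertices $p$ of $T$. The linked blocks are the sets $\partial\beta$, for blue vertices $\beta$ of $\mathcal T$.*

*Proof.* All the listed sets are homeomorphic to $\partial G$, so they are solid.

By Lemma 4.1, any solid set lies in the limit set of a vertex of $\mathcal T$. This vertex is not red, because a circle has no solid subset. If it is central, Lemma 4.1 applied to $T$ places the set in a translate of some $\partial p$. So every solid set lies in a listed set. By (4.1), listed sets coming from different vertices have finite intersection. Hence the listed sets are exactly the blocks.

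A set $\partial p$ contains no endpoint of a line. By (4.1), it misses the limit set of every vertex of $\mathcal T$ other than $o$. It also misses $\partial p'$ for each vertex $p'\ne p$ of $T$. So it is isolated.

The loops $\ell_c(\omega,0,b)$ and $\ell_c(\omega,1,b)$ are inverse to each other, and each carries its own blue piece. The endpoints of a blue line therefore lie in two different blocks $\partial\beta$. So every such block is linked. ∎

**Proposition 5.2.** *If $k\in K_{\rm no}$, then $\partial\Gamma_k$ has (P).*

*Proof.* First, $(\partial V)^+$ is thin. Indeed, for any blue vertex $\beta$, the subtree of $\mathcal T$ spanned by $o$ and its red neighbours lies beyond a single edge $\varepsilon$ leaving $\beta$. So $(\partial V)^+\cap\partial\beta\subset\partial\varepsilon$.

Let $\xi,\eta$ be the endpoints of a blue line in $\widetilde Y$. They lie in a linked block. Let $A$ be an isolated block.

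If $A$ belongs to a central vertex other than $o$, then it misses $(\partial V)^+$, by the proof of Lemma 5.1. In this case $(\partial V)^+$ is the required set, by Lemma 4.3(3).

Otherwise $A=\partial p$ for a vertex $p$ of $T$. If the blue line avoids $p$, then $\xi$ and $\eta$ lie in the same set $D(e)$, for some $e$ leaving $p$. If it passes through $p$, they lie in the sets corresponding to vertices $(g,0)$ and $(g,1)$ of $\mathrm{Wh}(p)$. In both cases, Lemma 4.2 gives a red component $I$ of $\mathrm{Wh}(p)$ such that

$$\xi,\eta\in M:=\bigcup_{e\in I}D(e).$$

The set $M^+$ is connected by Lemma 4.3(2), and it is thin because it lies in $(\partial V)^+$. It misses $A$ because $M^+\cap\partial V=M$. ∎

**Lemma 5.3.** *Let $\beta$ be a blue vertex of $\mathcal T$. The sets $D(\varepsilon)$, for $\varepsilon$ leaving $\beta$, are pairwise disjoint. Every thin connected set $C$ with more than one point lies in one of them.*

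*Proof.* The pairs $\partial\varepsilon$ are the limit sets of distinct cosets of a maximal cyclic subgroup in a torsion-free hyperbolic group. They are therefore pairwise disjoint. By (4.1), so are the sets $D(\varepsilon)$.

Suppose that $C$ lies in none of them. If $C$ misses $\partial\varepsilon$, then $C\cap D(\varepsilon)$ is open and closed in $C$ by (T1), so it is empty. Since $C\cap\partial\beta$ is finite, $C$ meets only finitely many of the sets $D(\varepsilon)$.

By (T2), $C$ is covered by these finitely many disjoint closed sets together with finitely many points outside them. Being connected and contained in no $D(\varepsilon)$, it is a single point. This is a contradiction. ∎

**Proposition 5.4.** *The boundary $\partial\Gamma_*$ does not have (P).*

*Proof.* Suppose that $\xi,\eta\in\partial\beta$ witness (P). Isolated blocks exist, so some thin connected set contains both points. By Lemma 5.3 and (4.1), $\{\xi,\eta\}=\partial\varepsilon$ for an edge $\varepsilon$ at $\beta$. After translating, we may assume that $\xi,\eta$ are the endpoints of a blue line in $\widetilde Y$.

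Choose a vertex $p$ of $T$ on this line, and put $A=\partial p$. By (P), there is a thin connected set $C\subset\partial\Gamma_*\setminus A$ containing $\xi$ and $\eta$.

*Step 1: $C$ lies in the red part of the boundary.* Let $X^r\subset X_*$ be the union of $Y$, the red pieces and their annuli. Let $\widetilde X^r$ be its lift containing $\widetilde Y$. Cutting $X_*$ only along the blue annuli gives a tree in which $\widetilde X^r$ is the space of a vertex $o'$. The blue vertices, and the sets $D(\varepsilon)$ at those vertices, are unchanged.

Let $\delta$ be an edge from $o'$ to a blue vertex. Since $\xi\in\partial o'\subset D(\bar\delta)$, Lemma 5.3 gives $C\subset D(\bar\delta)$. Thus $C\cap D(\delta)\subset\partial\delta\subset\partial o'$. This holds for every such $\delta$, so (T2) gives

$$C\subset\partial o'=\partial\widetilde X^r.$$

*Step 2: $A$ separates $\xi$ from $\eta$ in $\partial\widetilde X^r$.* The components of $\widetilde Y\setminus\widetilde P_p$ correspond to the vertices $(g,i)$ of $\mathrm{Wh}(p)$. Give each component the sign $i$.

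Every red line meets either one of these components, or two that are joined by a red edge of $\mathrm{Wh}(p)$. By Lemma 4.2, the components it meets have the same sign. Each component of $\widetilde X^r\setminus\widetilde Y$ is attached to $\widetilde Y$ along a single red line. Give it the sign of that line. We obtain a partition

$$\widetilde X^r\setminus\widetilde P_p=U_0\sqcup U_1$$

such that every path in $\widetilde X^r$ from $U_0$ to $U_1$ meets $\widetilde P_p$.

Apply (S) in the hyperbolic space $\widetilde X^r$. The sets $\Lambda U_0\setminus A$ and $\Lambda U_1\setminus A$ are disjoint, are closed in $\partial\widetilde X^r\setminus A$, and cover it. Our blue line passes through $p$ by edges $(g,0)$ and $(g,1)$. So one of these sets contains $\xi$ and the other contains $\eta$. This contradicts the connectedness of $C$. ∎

This completes the proof of Theorem A.

## 6. Proof of Corollary B

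Choose $K_{\rm yes}$ and $K_{\rm no}$ to be recursively inseparable: no recursive set contains the first and misses the second. For example, take the indices of machines that, run on their own index, halt with output $1$ and $0$ respectively. Apply Theorem A. A presentation of $\Gamma_k$ is computable from $k$.

**(a)** The set $\{k:\Gamma_k\sim\Gamma_*\}$ contains $K_{\rm yes}$ and misses $K_{\rm no}$. So it is not recursive.

**(b)** By Theorem A(3) and (4), $\Gamma_k$ is quasi-isometric to $\Gamma_*$ exactly when $k\notin K_{\rm no}$. The set $K_{\rm no}$ is recursively enumerable but not recursive, so its complement is not recursively enumerable.

**(c)** Suppose that an algorithm decides commensurability under the promise. Given any $k$, run three procedures in parallel:

* that algorithm on $\Gamma_k$;
* an enumeration of $K_{\rm no}$;
* a search for an isomorphism between finite-index subgroups of $\Gamma_k$ and $\Gamma_*$.

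Answer yes if the search succeeds. Answer no if $k$ appears in $K_{\rm no}$ or if the algorithm answers no. The promise fails only for $k\in K_{\rm no}$, and then the correct answer is no. So this procedure always halts and correctly decides whether $\Gamma_k$ is commensurable with $\Gamma_*$. This contradicts the proof of (a).

**(d)** Given a computable bound, we could list presentations of all subgroups of $\Gamma$ and $\Gamma_*$ up to that index. We could then compare them using the solution of the isomorphism problem [DGr1]. This would decide commensurability, contradicting (a). ∎
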